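\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{\large\bf Uniform inertial manifolds and the long-time inviscid limit
for the Benjamin-Ono-Burgers equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Benjamin-Ono-Burgers equation
$\partial_tu=\Hi\partial_x^2u-\partial_x(u^2)+\epsilon(\partial_x^2u+R|D|u)$,
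where $R\ge0$ measures a long-wave instability. Our estimates hold for arbitrary
$L^2$ data, for all times, and uniformly in the viscosity $\epsilon$. On the circle,
all solutions are attracted, at the optimal rate, to explicit finite-dimensional
manifolds of rational functions. If $N$ is the number of integers in $(0,R)$, the
global attractor has dimension exactly $2N$ for every $\epsilon$, and every inviscid
limit with $\epsilon t\to\infty$ is a quasi-periodic solution of the Benjamin-Ono
equation with at most $N$ open gaps. On the line, for $R=0$, every $L^2$ solution is
meromorphic in $x$ at positive times, with a pole-free strip whose width depends only
on $\epsilon t$ and the size of the data. The main tool is an exact dissipation
identity for the eigenvalues of the Lax operator.
\end{abstract}

\section{Introduction}

This paper deals with the Benjamin-Ono-Burgers (BOB) equation with a long-wave instability,
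\begin{equation}\label{BOB}
\begin{cases}
\partial_tu=\Hi\partial_x^2u-\partial_x(u^2)+\epsilon\,(\partial_x^2u+R|D|u),\quad t>0,\\
u(x,0)=\phi(x).
\end{cases}
\end{equation}
Here $0<\epsilon\le1$, $R\ge0$, $u$ is real, $\Hi$ is the Hilbert transform, with symbol
$-i\operatorname{sgn}\xi$, and $|D|=\Hi\partial_x$. Unless the line is specified,
$x\in\T=\R/2\pi\mathbb Z$, and a Galilean transformation lets us assume that $\phi$ has
mean zero.

For $\epsilon=0$ one obtains the Benjamin-Ono (BO) equation of internal waves \cite{Ben,Ono},
\begin{equation}\label{BO}
\partial_tu=\Hi\partial_x^2u-\partial_x(u^2).
\end{equation}
For $R=0$, \eqref{BOB} is the model of Edwin and Roberts \cite{ER}, and the substitution
$u\mapsto-2u(-x,t)$ gives the form used in \cite{CGH}. For $R>0$ it is the Chen-Lee
model of plasma turbulence \cite{LC,QCL} on a circle of length $2\pi R$, rescaled to $\T$.
The wave number $m\ge1$ has linear growth rate $\epsilon m(R-m)$.

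Following Tao's introduction of a gauge transformation \cite{Tao}, BO was solved in $L^2$
\cite{IK,Mol1}. It is now known to be globally well-posed in $H^s$ for $s>-1/2$
\cite{GKT,KLV}. For $R=0$ the inviscid limit was obtained in $H^1$ by Guo, Peng, Wang and
Wang \cite{GPWW} and in $H^{1/2}$ by Molinet \cite{Mol2}. Chen, Guo and Han \cite{CGH}
reached the $L^2$ level, locally in time, for small data with extra low-frequency structure.
They identified the lack of a gauge transformation for BOB as the obstacle to removing that
structure. For $R>0$, Pastr\'an and Ria\~no proved well-posedness at fixed $\epsilon$
\cite{PR1,PR2} and studied the limit $\epsilon\to0$ for $s>3/2$ \cite{PR2}.

These inviscid limits concern bounded time intervals, on which dissipation and instability
have no time to act. We ask what happens at times of order $1/\epsilon$ and beyond. Does
the number of degrees of freedom stay bounded as $\epsilon\to0$? Which solutions of BO does
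a weak viscosity select?

Lee and Chen \cite{LC} found exact solutions of \eqref{BOB} with finitely many complex
poles; see \cite{TFH} for the equation without dispersion. Qian, Chen and Lee \cite{QCL}
argued, from a completeness property of this ansatz and a stability analysis, that finitely
many poles govern the long-time behavior, and they observed chaotic pole motion. Without
dispersion, a compact attractor was constructed in \cite{GH}, and the Cole-Hopf
transformation was used in \cite{Vuk} to obtain inertial manifolds for related Burgers
equations. Integrable structures have been applied to dissipative perturbations of KdV by
Ercolani, McLaughlin and Roitner \cite{EMR}, and to BO with damping on the first Fourier
modes by Gassot \cite{Gas}. We know of no earlier finite-dimensional reduction of
\eqref{BOB} that covers general data uniformly in $\epsilon$. The general theory
\cite{FST,Tem} needs the dissipation to dominate the nonlinearity, whereas here their sizes
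are $\epsilon$ and $1$. Averaging over the BO flow runs into resonances.

We answer both questions. The number of degrees of freedom is independent of $\epsilon$,
and only finite-gap solutions of BO are selected.

The proof has three steps. First, we write $u=v-\epsilon\Hi v$. The equation for $v$ is BO
plus $\epsilon$ times a vector field tangent to every finite-gap manifold of BO. Second, the
eigenvalues of the Lax operator of $v$ satisfy an exact identity (Lemma \ref{identity}),
whose right side has a sign for all high eigenvalues. It is an identity at each instant, so
resonances play no role. Third, we compare these eigenvalues with the Fourier tails of Tao's
gauge variable, formed from $v$ in place of $u$. The tails then obey a Gaussian bound, as
for the heat equation, uniformly in $\epsilon$ and $t$ (Proposition \ref{gauss}). This
supplies a gauge transformation for BOB.

Let $L^2_0$ denote the real functions in $L^2(\T)$ of mean zero, and let $S_\epsilon(t)$ be
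the solution semigroup of \eqref{BOB} on $L^2_0$. For $n\ge0$ put
\begin{equation}\label{Mn}
\M_n^\epsilon=\Big\{2\re\Big[(1+i\epsilon)\sum_{j=1}^n
\frac{q_je^{ix}}{1-q_je^{ix}}\Big]:\ q_j\in\mathbb C,\ |q_j|<1\Big\},
\qquad \M_n=\M_n^0 .
\end{equation}
This is a closed real-analytic submanifold of $L^2_0$ of dimension $2n$. The set $\M_n$
consists of the BO potentials whose spectral gaps of index greater than $n$ are closed
\cite{GK}. Distances below are taken in $L^2$.

\begin{thm}\label{thm1}
Let $R\ge0$ and $K>0$, and let $N$ be the number of integers in $(0,R)$. In (a) and (b),
$u(t)=S_\epsilon(t)\phi$ with $\epsilon\in(0,1]$, $\phi\in L_0^2$ and $\|\phi\|_{L^2}\le K$.
The constants $n_0,C$ depend only on $R,K$, and $C_n$ only on $n,R,K$.

(a) For all $t\ge0$ and $n\ge n_0$,
\begin{equation}\label{a1}
\dist(u(t),\M_n^\epsilon)\le Ce^{-\epsilon n^2t/2}.
\end{equation}
For every $t>0$ the solution has a pole expansion
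\begin{equation}\label{a2}
u(x,t)=2\re\Big[(1+i\epsilon)\sum_{j\ge1}\frac{q_j(t)e^{ix}}{1-q_j(t)e^{ix}}\Big],
\end{equation}
where $1>|q_1(t)|\ge|q_2(t)|\ge\cdots$ and $|q_j(t)|\le Ce^{-\epsilon jt/16}$ for $j\ge2n_0$.

(b) Each $\M_n^\epsilon$ is positively invariant. If $n+1>R$, it is an inertial manifold,
uniformly in $\epsilon$:
\begin{equation}\label{b1}
\dist(u(t),\M_n^\epsilon)\le C_n\,e^{-(n+1)(n+1-R)\epsilon t},\qquad t\ge0.
\end{equation}
The exponent cannot be improved. If $n+1=R$, the distance is at most
$C(1+\epsilon t)^{-1/2}$.

(c) There are $r_1,r_2>0$, depending only on $R$, such that for every $\epsilon\in(0,1]$
the semigroup has a global attractor $\A_\epsilon$ with
\[
\M_N^\epsilon\cap\{\|u\|_{L^2}\le r_1\}\ \subset\ \A_\epsilon\ \subset\
\M_N^\epsilon\cap\{\|u\|_{L^2}\le r_2\}.
\]
In particular, the Hausdorff and box dimensions of $\A_\epsilon$ both equal $2N$.

(d) Let $\epsilon_j\to0$ and $\epsilon_jt_j\to\infty$, and let $\phi_j$ be bounded in
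$L^2_0$. Then a subsequence of $S_{\epsilon_j}(t_j+\cdot)\phi_j$ converges in
$C([-T,T];H^s)$, for all $T$ and $s$, to a solution of \eqref{BO} with values in $\M_N$.
This solution is quasi-periodic with at most $N$ frequencies. Conversely, every solution of
\eqref{BO} in $\M_N$ with $L^2$ norm at most $r_1/2$ is such a limit.
\end{thm}

Our gauge estimate is invariant under scaling, so it passes to the line. For the equation
considered in \cite{CGH} it gives the following, with no smallness or low-frequency
assumption. Here $P_{>\xi}$ is the Fourier projection onto $(\xi,\infty)$.

\begin{thm}\label{thm2}
There are absolute constants $C_0,C,c>0$ with the following property. Let $R=0$,
$\epsilon\in(0,1]$, and let $u$ solve \eqref{BOB} on the line with real data
$0\ne\phi\in L^2(\R)$. Put $v=(1-\epsilon\Hi)^{-1}u$ and $\Psi=\exp(-i\int_0^xv)$.
Then for all $t>0$,
\begin{equation}\label{line1}
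\|P_{>\xi}\,\partial_x\Psi(t)\|_{L^2}\le e^{-\epsilon\xi^2t/2}\|\phi\|_{L^2}
\qquad\text{if }\ \xi\ge C_0\|\phi\|_{L^2}^2 .
\end{equation}
The function $u(\cdot,t)$ extends meromorphically to $\mathbb C$, with only simple poles, and
\begin{equation}\label{line2}
\|e^{y|D|}u(t)\|_{L^2}\le C\|\phi\|_{L^2}\qquad\text{for }\
0\le y\le c\min\big\{\sqrt{\epsilon t},\ \|\phi\|_{L^2}^{-2}\big\}.
\end{equation}
\end{thm}

\begin{rem}\rm
Theorem \ref{thm1} reduces the long-time dynamics to the ordinary differential equation
\eqref{psi} for a polynomial of degree at most $N$. We do not classify the orbits of that
equation. When $1<R\le2$, formula \eqref{top} shows that $\A_\epsilon$ is the disc
$|q_1|^2\le(R-1)/(R+1)$ in $\M_1^\epsilon$, whose boundary is a traveling wave.
\end{rem}

{\bf Notations.} On $\T$ we use the measure $dx/2\pi$, with inner product
$\la f,g\ra=\int f\bar g$, norm $\|f\|$, and $\hat f(m)=\la f,e^{imx}\ra$. We write
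$D=-i\partial_x$, and $\partial_x^{-1}$ is the primitive of mean zero. The projections
$P_{>n}$, $P_{\ge0}$ and $P_{<0}$ refer to signed frequencies, and $f_+=P_{>0}f$,
$f_-=P_{<0}f$. The space $H^s_0$ is $H^s\cap L^2_0$. The differential of a map $F$ in the
direction $w$ is $dF[w]$. Constants are independent of $\epsilon$ and $t$ unless otherwise
indicated.

\section{Function spaces and known results}

For fixed $\epsilon>0$, \eqref{BOB} is a subcritical parabolic equation on $\T$ or $\R$.
Its linear propagator satisfies
$\|\partial_xW_\epsilon(t)\|_{L^1\to L^2}\le C_\epsilon t^{-3/4}$ for $0<t\le1$, and
\begin{equation}\label{energy}
\frac12\frac d{dt}\|u\|^2=\epsilon\big(R\la|D|u,u\ra-\|\partial_xu\|^2\big).
\end{equation}
The standard contraction argument therefore gives, for $L^2$ data, a global solution in
$C([0,\infty);L^2)$. It is unique in $L^\infty_{loc}([0,\infty);L^2)$, smooth for $t>0$,
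and continuous with respect to the data. See \cite{PR1,PR2} for stronger statements.

\begin{defn}
For $v\in L^2_0$ the gauge variables are
\[
\psi=\exp(-i\partial_x^{-1}v_+),\qquad \Psi=\exp(-i\partial_x^{-1}v)=\psi/\bar\psi .
\]
\end{defn}

We regard $\psi$ as a holomorphic function of $z=e^{ix}$ in the unit disc. For $s\ge0$ the
map $v\mapsto\psi$ is a real-analytic diffeomorphism from $H^s_0$ onto the open set of
functions in $1+P_{>0}H^{s+1}$ without zeros in the closed disc. Its inverse is given by
$v_+=-D\psi/\psi$. Comparing with \eqref{Mn}, we see that
\[
v\in\M_n\iff\psi\text{ is a polynomial of degree at most }n .
\]
Hence $\M_n$ is a closed submanifold of $H^s_0$ of dimension $2n$. Its intersection with a
closed ball of $L^2$ is compact, because there $\psi$ and $1/\psi$ are uniformly bounded in
the disc. Moreover $\M_n^\epsilon=(1-\epsilon\Hi)\M_n$, and $1-\epsilon\Hi$ multiplies the
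norm of $H^s_0$ by $\sqrt{1+\epsilon^2}$.

\begin{lem}\label{distlem}
Let $s\ge0$ and $\|v\|_{H^s}\le K$. For all $n\ge0$, with constants depending only on $s,K$,
\[
\dist_{H^s}(v,\M_n)\le C\|P_{>n}\psi\|_{H^{s+1}}\le C'\|P_{>n}\Psi\|_{H^{s+1}} .
\]
\end{lem}
{\bf Proof.} Since $H^{s+1}$ is an algebra, $\|\psi^{\pm1}\|_{H^{s+1}}\le C$. Let
$\rho=\psi^{-1}P_{>n}\psi$. If $\rho$ is small in $H^{s+1}$, define $\tilde v\in H^s_0$ by
$\tilde v_+=v_+-D\log(1-\rho)$. Its gauge variable is $\psi-P_{>n}\psi$, so
$\tilde v\in\M_n$ and the first inequality follows. If $\rho$ is not small, use $0\in\M_n$.
Since $\bar\psi$ has no positive frequencies, $P_{>n}\psi=P_{>n}(\bar\psi\,P_{>n}\Psi)$,
which gives the second inequality. $\hfill\Box$

\medskip
The Lax operator of BO is $L_vf=Df-P_{\ge0}(vf)$, acting on $L^2_+=P_{\ge0}L^2$. We use the
following results of G\'erard and Kappeler \cite{GK}.

\begin{lem}\label{GKlem}
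(a) For $v\in L^2_0$, the operator $L_v$ is self-adjoint with compact resolvent. Its
eigenvalues $\lambda_0<\lambda_1<\cdots$ are simple and continuous in $v\in L^2_0$. The gaps
$\gamma_m=\lambda_m-\lambda_{m-1}-1$ are nonnegative, and
\begin{equation}\label{trace}
s_n:=n-\lambda_n=\sum_{m>n}\gamma_m,\qquad \|v\|^2=2\sum_{m\ge1}m\gamma_m .
\end{equation}

(b) Let $f_n$ be a normalized eigenfunction for $\lambda_n$. Then $\lambda_n$ and
$a_n:=|\la1,f_n\ra|$ are constant along smooth solutions of \eqref{BO}.

(c) Solutions of \eqref{BO} in $\M_n$ are quasi-periodic with at most $n$ frequencies.
\end{lem}

By \eqref{trace},
\begin{equation}\label{snb}
0\le s_n\le\frac{\|v\|^2}{2(n+1)} .
\end{equation}
The unimodular functions $e_n=e^{inx}\bar\Psi$ satisfy
\begin{equation}\label{en}
(D-v)e_n=ne_n .
\end{equation}
If $v\in\M_n$, then $e_m\in L^2_+$ for $m\ge n$, so $L_ve_m=me_m$. Eigenvalues are at least
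one apart, so these are all the eigenvalues in $[n,\infty)$. As $s_m\to0$, it follows that
\begin{equation}\label{onM}
\lambda_n=n,\qquad f_n=e_n,\qquad \la1,e_n\ra=\hat\Psi(n)=\hat\psi(n)\qquad\text{on }\M_n .
\end{equation}

\section{Uniform bounds and invariant manifolds}

We first adapt Goodman's moving background argument \cite{Goo}. Taking the background of size
$\epsilon$ makes the result uniform.

\begin{lem}\label{absorb}
There is $r_2=r_2(R)$ such that
$\|S_\epsilon(t)\phi\|\le2e^{-\epsilon t/4}\|\phi\|+r_2$ for all $t\ge0$.
\end{lem}
{\bf Proof.} Let $A=1+R^2/2$. Choose a smooth $\chi\ge0$ of mean one, supported in an interval
of length $1/(4\pi A)$, and let $\theta=A\partial_x^{-1}(1-\chi)$. A subscript $\xi$ denotes
translation by $\xi$. The variance of $u$ with respect to $\chi_\xi$ is at most the square of
its oscillation on the support, so
\[
\la u^2,\chi_\xi\ra-\la u,\chi_\xi\ra^2\le\frac1{2A}\|\partial_xu\|^2 .
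\]
Define $\xi(t)$ by $\dot\xi=\la u,\chi_\xi\ra$, $\xi(0)=0$, and let
$J=\frac12\|u-\epsilon\theta_\xi\|^2$. Since $u$ has mean zero, \eqref{energy} gives
\begin{align*}
\epsilon^{-1}\dot J
&=R\la|D|u,u\ra-\|\partial_xu\|^2-A\|u\|^2
+A\big(\la u^2,\chi_\xi\ra-\la u,\chi_\xi\ra^2\big)\\
&\quad-\big\la\Hi\partial_x^2u+\epsilon(\partial_x^2+R|D|)u,\ \theta_\xi\big\ra
\ \le\ -\|u\|^2+C\|u\|.
\end{align*}
Here we used $R|m|\le(m^2+R^2)/2$. Since $J\le\|u\|^2+C$, we obtain
$\dot J\le\epsilon(C-J/2)$. The lemma follows from $\|u\|^2\le4J+C$. $\hfill\Box$

\begin{lem}\label{split}
The function $u=(1-\epsilon\Hi)v$ solves \eqref{BOB} if and only if
\begin{equation}\label{veq}
\partial_tv=X(v)+\epsilon Y(v),
\end{equation}
where
\[
X(v)=\Hi\partial_x^2v-\partial_x(v^2),\qquad
Y(v)=-|D|\big(|D|v-Rv+(\Hi v)^2\big).
\]
Both $X$ and $Y$ are tangent to each $\M_n$. On $\M_n$ with $n\ge1$,
\begin{equation}\label{top}
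d\hat\psi(n)[X]=i(n^2-\|v\|^2)\hat\psi(n),\qquad d\hat\psi(n)[Y]=\kappa_n\hat\psi(n),
\end{equation}
where $\kappa_n=n(R-n)-\|v\|^2$. The manifolds $\M_n^\epsilon$ are positively invariant under
$S_\epsilon(t)$.
\end{lem}
{\bf Proof.} We have $u_+=(1+i\epsilon)v_+$ and $(u^2)_+=u_+^2+2(|u_+|^2)_+$. With
$b=\epsilon-i$, equation \eqref{BOB} is therefore equivalent to
\[
\partial_tv_+=D\big[-bDv_++\epsilon Rv_++bv_+^2-2\bar b\,(|v_+|^2)_+\big].
\]
Since $((\Hi v)^2)_+=-v_+^2+2(|v_+|^2)_+$, this is \eqref{veq}. Now $D\psi=-v_+\psi$ and
$D^2\psi=(v_+^2-Dv_+)\psi$. Hence, for smooth $v$ and every real $\epsilon$,
\begin{equation}\label{psi}
\begin{split}
d\psi[X+\epsilon Y]&=(-bD^2+\epsilon RD)\psi+2\bar b\,(|v_+|^2)_+\,\psi\\
&=(-bD^2+\epsilon RD-\bar b\|v\|^2)\psi-2\bar b\,\big(v_-D\psi+(|v_+|^2)_-\,\psi\big).
\end{split}
\end{equation}
In the second line we used $(|v_+|^2)_+=v_+v_--\frac12\|v\|^2-(|v_+|^2)_-$.

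The first line of \eqref{psi} has only positive frequencies. If $\psi$ has degree at most $n$,
the second line has no frequency above $n$, and its $n$th coefficient is
$(-bn^2+\epsilon Rn-\bar b\|v\|^2)\hat\psi(n)$. This proves tangency and \eqref{top}.

Thus \eqref{veq} restricts to an ordinary differential equation on $\M_n$. By uniqueness, its
solutions coincide with those of the partial differential equation. By Lemma \ref{absorb} they
stay in compact subsets of $\M_n$ for $t\ge0$. $\hfill\Box$

\medskip
The invariance of $\M_n^\epsilon$ restates the pole ansatz of \cite{LC}. We shall use the
splitting \eqref{veq} away from these manifolds as well.

\section{Uniform spectral estimates}

In this section $v\in L^2_0$ is smooth and $\lambda_n,s_n,f_n,a_n$ refer to $L_v$. Put
$g_n=(vf_n)_-$. The eigenvalue equation then reads
\begin{equation}\label{eig}
(D-v-\lambda_n)f_n=-g_n .
\end{equation}

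\begin{lem}\label{identity} (Dissipation identity)
Along smooth solutions of \eqref{veq}, for every $n\ge0$,
\begin{equation}\label{diss}
\frac{d}{dt}s_n=-2\epsilon\,\big\la(|D|+v+\lambda_n-R)g_n,\ g_n\big\ra .
\end{equation}
\end{lem}
{\bf Proof.} We drop the index $n$. First-order perturbation theory gives
$ds[w]=\la w,|f|^2\ra$, and $ds[X]=0$ by Lemma \ref{GKlem}(b). By \eqref{eig},
\[
D|f|^2=\bar fDf-f\,\overline{Df}=f\bar g-\bar fg .
\]
The first term on the right has only positive frequencies and the second only negative ones.
Hence $|D||f|^2=2\re(f\bar g)$, and
\begin{equation}\label{id1}
ds[Y]=-2\re\big\la\big(|D|v-Rv+(\Hi v)^2\big)f,\ g\big\ra .
\end{equation}
We evaluate the terms, using that $g\perp L^2_+$. First, $\la vf,g\ra=\|g\|^2$. Next,
$|D|v+Dv\in L^2_+$, so by \eqref{eig}
\begin{align*}
\la(|D|v)f,g\ra&=-\la(Dv)f,g\ra=-\la D(vf),g\ra+\la vDf,g\ra\\
&=\la(|D|+\lambda-v)g,g\ra+\la v^2f,g\ra .
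\end{align*}
Finally, $v^2+(\Hi v)^2=4v_+v_-$. Since $v_-g$ has only negative frequencies and $(v_-f)_-=g$,
\[
4\re\la v_+v_-f,g\ra=4\re\la v_-f,v_-g\ra=4\re\la g,v_-g\ra=2\la vg,g\ra .
\]
Inserting these formulas in \eqref{id1} gives \eqref{diss}. $\hfill\Box$

\medskip
To exploit \eqref{diss} we compare $s_n$ and $g_n$ with
\[
Q_n=\sum_{m>n}m|\hat\Psi(m)|^2 .
\]
That Tao's gauge approximates the spectral data at high frequency is due to G\'erard, Kappeler
and Topalov \cite{GKT2}. We need a version with a relative error, since $s_n$ will be
extremely small. For $n\ge1$ let $\|w\|_{(n)}^2=\la(n+|D|)w,w\ra$. The embedding
$H^{1/4}\subset L^4$ and the inequality $(1+|m|)^{1/2}\le n^{-1/2}(n+|m|)$ give
\begin{equation}\label{sob}
\|w\|^2\le n^{-1}\|w\|_{(n)}^2,\qquad \|w\|_{L^4}^2\le Cn^{-1/2}\|w\|_{(n)}^2 .
\end{equation}

\begin{lem}\label{compare}
There are absolute constants $\eta_0,C>0$ such that, if $n\ge1$ and
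$\eta:=n^{-1/2}\|v\|\le\eta_0$, then
\[
|s_n-Q_n|\le C\eta\,Q_n,\qquad \|g_n\|_{(n)}^2\ge(1-C\eta)\,n^2s_n .
\]
\end{lem}
{\bf Proof.} We drop the index $n$ from $\lambda,s,Q,e,f,g$. Note that
$\|e_-\|_{(n)}^2=Q$. From $\|D\Psi\|=\|v\|$ and \eqref{snb} we have $Q\le\eta^2$ and
$s\le\eta^2$. Define
\[
y=(D-\lambda)^{-1}g=-(\lambda+|D|)^{-1}g .
\]
By \eqref{eig}, $(D-v-\lambda)(f+y)=-vy$. Write
\begin{equation}\label{dec}
f+y=(\alpha+r)e,\qquad \alpha\in\mathbb C,\quad\la r,1\ra=0 .
\end{equation}
By \eqref{en}, $(D+s)(\alpha+r)=-\bar evy$. Subtracting the mean, we obtain
\[
\|r\|_{L^\infty}\le C\|Dr\|_{L^1}\le Cs\|r\|_{L^\infty}+C\|v\|\|y\| .
\]
For small $\eta_0$ this gives $\|r\|_{L^\infty}\le C\eta\|y\|_{(n)}$.

Now insert \eqref{dec} in $g=(vf)_-$. By \eqref{en}, $(ve)_-=-(n+|D|)e_-$, and so
\[
(n+|D|)(y-\alpha e_-)=sy+(vy-vre)_- .
\]
Pair this with $w=y-\alpha e_-$. By \eqref{sob},
\[
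\|w\|_{(n)}^2\le s\|y\|\|w\|+\|v\|\|y\|_{L^4}\|w\|_{L^4}+\|v\|\|r\|_{L^\infty}\|w\|
\le C\eta\|y\|_{(n)}\|w\|_{(n)} .
\]
Consequently
\begin{equation}\label{ye}
\|y-\alpha e_-\|_{(n)}\le C\eta|\alpha|Q^{1/2},\qquad
\|y\|_{(n)}=(1+O(\eta))|\alpha|Q^{1/2}.
\end{equation}
In particular $\|y\|+\|r\|_{L^\infty}\le C\eta|\alpha|$. Since $\|f\|=1$ and $|e|=1$,
\eqref{dec} yields $|\alpha|=1+O(\eta)$ and $\la f,e\ra=\alpha+O(\eta)$.

Pairing \eqref{eig} with $e$ and using \eqref{en} and \eqref{ye}, we get
\[
s\la f,e\ra=-\la g,e_-\ra=\la(n-s+|D|)y,e_-\ra=\alpha Q+O(\eta Q).
\]
This is the first assertion. On negative frequencies $\lambda+|D|\ge n$. Hence
$\|g\|_{(n)}\ge n\|y\|_{(n)}$, and the second assertion follows from \eqref{ye}. $\hfill\Box$

\begin{prop}\label{gauss} (Gauge estimate)
There is an absolute constant $C_0$ with the following property. Let $v$ solve \eqref{veq}
with data in $L^2_0$, and suppose $\|v\|\le K$ on $[0,t]$. Then for every positive integer
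$n\ge C_0(K^2+R)$,
\[
\|P_{>n}\partial_x\Psi(t)\|\le e^{-\epsilon n^2t/2}\|v(0)\| .
\]
\end{prop}
{\bf Proof.} Let $j\ge n$. If $C_0$ is large, Lemma \ref{compare} gives $Q_j\le2s_j$ on
$(0,t]$. Together with \eqref{snb} and \eqref{sob}, it also gives
\[
\la(|D|+v+\lambda_j-R)g_j,g_j\ra
\ge\Big(1-\frac{CK}{\sqrt j}-\frac Rj\Big)\|g_j\|_{(j)}^2\ge\frac12j^2s_j .
\]
By Lemma \ref{identity} and the continuity of $s_j$ at time zero,
$s_j(t)\le e^{-\epsilon j^2t}s_j(0)$. Summing by parts twice and using \eqref{trace},
\begin{align*}
\|P_{>n}\partial_x\Psi(t)\|^2&=nQ_n(t)+\sum_{j\ge n}Q_j(t)
\le2e^{-\epsilon n^2t}\Big(ns_n(0)+\sum_{j\ge n}s_j(0)\Big)\\
&=2e^{-\epsilon n^2t}\sum_{m>n}m\gamma_m(0)\le e^{-\epsilon n^2t}\|v(0)\|^2 .
\end{align*}
This proves the proposition. $\hfill\Box$

\medskip
The remaining gaps, finitely many, will be closed one at a time. We measure them by the
conserved quantities $a_n$ of BO, so that every error term carries a factor $\epsilon$.
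Write $\delta_n(v)=\dist_{H^3}(v,\M_n)$.

\begin{lem}\label{low}
Let $\mathcal K\subset H^3_0$ be compact and $n\ge1$. There is $C=C(n,R,\mathcal K)$ such that
\begin{equation}\label{low1}
\delta_{n-1}\le C(a_n+\delta_n)\qquad\text{on }\mathcal K .
\end{equation}
Along any smooth solution of \eqref{veq} lying in $\mathcal K$, the function $a_n$ is locally
Lipschitz in $t$, and almost everywhere
\begin{equation}\label{low2}
\frac d{dt}a_n\le\epsilon\,(\kappa_na_n+C\delta_n).
\end{equation}
\end{lem}
{\bf Proof.} Suppose a locally Lipschitz map $F$ from $H^3_0$ to a Banach space vanishes on
$\M_n$. Then
\begin{equation}\label{vanish}
\|F(v)\|\le C\delta_n(v)\qquad\text{for }v\in\mathcal K .
\end{equation}
Indeed, by compactness $F$ is bounded on $\mathcal K$ and uniformly Lipschitz on the balls of
some fixed radius centered in $\mathcal K$.

We apply \eqref{vanish} to $P_{>n}\psi\in H^4$ and, by \eqref{onM}, to $a_n-|\hat\psi(n)|$.
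This gives $\|P_{>n-1}\psi\|_{H^4}\le C(a_n+\delta_n)$, and \eqref{low1} follows from Lemma
\ref{distlem}.

Let $E_n$ be the spectral projection of $L_v$ onto $\mathbb Cf_n$, and let $\varphi_n=E_n1$,
so that $a_n=\|\varphi_n\|$. The eigenvalue is simple and $H^1\subset L^\infty$, so $E_n$
depends smoothly on $v\in H^1_0$. The map $Y:H^3_0\to H^1_0$ is smooth. Hence
\[
F=E_n\,d\varphi_n[Y]-\kappa_n\varphi_n
\]
is a smooth map from $H^3_0$ to $L^2_+$.

We claim that $F$ vanishes on $\M_n$. There $\varphi_n=\hat\psi(n)e_n$ by \eqref{onM}. Since
$Y$ is tangent to $\M_n$, we may differentiate this identity along $Y$. By \eqref{top},
\[
d\varphi_n[Y]=\kappa_n\varphi_n+i\hat\psi(n)\,(\partial_x^{-1}Y)\,e_n .
\]
The last term is orthogonal to $e_n$, because $|e_n|=1$ and $\partial_x^{-1}Y$ has mean zero.
This proves the claim.

By Lemma \ref{GKlem}(b), $d(a_n^2)[X]=0$. Therefore \eqref{vanish} gives
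\[
\frac12\frac d{dt}a_n^2=\epsilon\re\la d\varphi_n[Y],\varphi_n\ra
=\epsilon\big(\kappa_na_n^2+\re\la F,\varphi_n\ra\big)
\le\epsilon\,a_n(\kappa_na_n+C\delta_n).
\]
This is \eqref{low2} where $a_n>0$. At a zero of $a_n$ the derivative vanishes if it exists.
$\hfill\Box$

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

We work with $v=(1-\epsilon\Hi)^{-1}u$ and the slow time $\tau=\epsilon t$. It suffices to
estimate the distance from $v$ to $\M_n$. By Lemma \ref{absorb}, $\|v(t)\|\le K_1:=2K+r_2$
for all $t\ge0$. Fix an integer $n_0\ge\max\{3,\,C_0(K_1^2+R)\}$.

\medskip
{\bf Proof of Theorem \ref{thm1}(a).} Proposition \ref{gauss} and Lemma \ref{distlem} give
\eqref{a1}. They also give
\begin{equation}\label{coef}
|\hat\psi(m)|\le Ce^{-\tau(m-1)^2/2}\le Ce^{-\tau m^2/4}\qquad\text{for }m>n_0 .
\end{equation}
So for $\tau>0$, $\psi$ is an entire function of $z$ of order zero. It equals $1$ at the
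origin and has no zeros in the closed unit disc. By Hadamard's theorem,
$\psi=\prod_j(1-q_jz)$ with $1>|q_1|\ge|q_2|\ge\cdots$ and $\sum|q_j|<\infty$, where
$q_j=0$ is allowed. Now $v_+=-D\psi/\psi$ gives \eqref{a2}.

Let $j\ge2n_0$ and $\rho=e^{\tau j/8}$. The $H^1$ bound on $\psi$ and H\"older's inequality
give $\sum_m|\hat\psi(m)|^{3/4}\le C$. By Jensen's formula and \eqref{coef},
\[
(|q_j|\rho)^j\le\max_{|z|=\rho}|\psi|\le C\sup_m|\hat\psi(m)|^{1/4}\rho^m
\le Ce^{\tau jn_0/8}+C\sup_me^{\tau(2jm-m^2)/16}\le Ce^{\tau j^2/16}.
\]
Hence $|q_j|\le Ce^{-\tau j/16}$. $\hfill\Box$

\medskip
Since $|\psi|$ is bounded below, \eqref{coef} also implies that for every $s$,
\begin{equation}\label{smooth}
\|v(t)\|_{H^s}\le C(s,R,K)\qquad\text{for }\tau\ge1 .
\end{equation}
Thus for $\tau\ge1$ all the solutions considered lie in one compact set
$\mathcal K\subset H^3_0$, which depends only on $R$ and $K$.

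\medskip
{\bf Proof of Theorem \ref{thm1}(b).} Invariance was shown in Lemma \ref{split}. The distance
bounds are trivial for $\tau\le1$, because $0\in\M_n$. So let $\tau\ge1$, and put
$\mu_m=m(m-R)$.

Suppose $n+1>R$. Then $0<\mu_{n+1}<\mu_{n+2}<\cdots$. Fix $\mu\in(\mu_{n+1},\mu_{n+2})$.
By \eqref{coef}, \eqref{smooth} and Lemma \ref{distlem}, the bound
\begin{equation}\label{ind}
\delta_m(v)\le Ce^{-\mu\tau}
\end{equation}
holds for some $m\ge n+1$ depending only on $n,R,K$. Whenever \eqref{ind} holds, \eqref{low2}
gives
\[
\frac{d}{d\tau}a_m\le-\mu_ma_m+Ce^{-\mu\tau},\qquad 0\le a_m\le1 .
\]
Hence $a_m\le Ce^{-\min\{\mu,\mu_m\}\tau}$, and by \eqref{low1} the same bound holds for
$\delta_{m-1}$. If $m\ge n+2$, this is \eqref{ind} with $m-1$ in place of $m$. After finitely
many steps we reach $m=n+1$, and one more step gives $\delta_n\le Ce^{-\mu_{n+1}\tau}$. This
proves \eqref{b1}.

Suppose next that $n+1=R$. We have just shown that $\delta_R\le Ce^{-\tau}$. We also have
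$a_R\le2\|v\|$. This is clear if $\|v\|\ge1$. Otherwise $\lambda_R\ge1/2$ by \eqref{snb},
while $L_v1=-v_+$ gives $\lambda_Ra_R\le\|v\|$. So \eqref{low2} yields
\[
\frac d{d\tau}a_R\le-\frac14a_R^3+Ce^{-\tau}.
\]
For large $B$, the function $B\tau^{-1/2}$ is a supersolution on $[1,\infty)$. Hence
$a_R\le B\tau^{-1/2}$, and $\delta_n\le C\tau^{-1/2}$ by \eqref{low1}.

For optimality, let $m=n+1>R$ and start from $\psi=1-qe^{imx}$ with $q\ne0$ small. The
solution stays in $\M_m$ and stays $2\pi/m$-periodic, so $\psi$ keeps this form. By \eqref{top},
\[
\frac d{d\tau}|q|=-\Big(\mu_m+\frac{2m^2|q|^2}{1-|q|^2}\Big)|q| ,
\]
so $|q|\ge ce^{-\mu_m\tau}$. The function $v\mapsto\hat\psi(m)$ is Lipschitz on balls of
$L^2_0$ and vanishes on $\M_n$. Therefore $\dist(v,\M_n)\ge c'e^{-\mu_m\tau}$. $\hfill\Box$

\medskip
{\bf Proof of Theorem \ref{thm1}(c).} By Lemma \ref{absorb} and \eqref{smooth}, the continuous
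semigroup $S_\epsilon(t)$ has a compact absorbing set. It therefore has a global attractor
$\A_\epsilon$, which is the union of the bounded complete trajectories \cite[Chapter I]{Tem}.
We have $\A_\epsilon=S_\epsilon(t)\A_\epsilon$ for all $t$, and $N+1\ge R$. Letting
$t\to\infty$ in Lemma \ref{absorb} and in part (b) gives the second inclusion.

If $N=0$, this shows that $\A_\epsilon=\{0\}$. Let $N\ge1$, and let $v\in\M_N$ with
$\|v\|\le1$. Since $\psi$ has degree at most $N$, we have $\|\psi-1\|_{H^2}\le C\|v\|$. The
identity $v_+=-D\psi+(1-\psi^{-1})D\psi$ then gives $\|P_{>N}v\|_{H^1}\le C\|v\|^2$. As
$m(R-m)>0$ for $1\le m\le N$, \eqref{energy} shows that on this part of $\M_N$
\[
\frac d{d\tau}\|v\|^2=4\sum_{m\ge1}m(R-m)|\hat v(m)|^2\ge c\|v\|^2-C\|v\|^4 .
\]
Choose $r_1=r_1(R)\le1$ so that the right side is positive for $0<\|v\|\le r_1$. The compact
set $\M_N\cap\{\|v\|\le r_1\}$ is then backward invariant for the ordinary differential
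equation on $\M_N$. Each of its points therefore lies on a bounded complete trajectory. Since
$\|v\|\le\|u\|$, the first inclusion follows.

Thus $\A_\epsilon$ is a compact subset, with nonempty interior, of a smooth submanifold of
dimension $2N$. Its Hausdorff and box dimensions equal $2N$. $\hfill\Box$

\medskip
{\bf Proof of Theorem \ref{thm1}(d).} Fix $T$. For large $j$, the functions
$u_j=S_{\epsilon_j}(t_j+\cdot)\phi_j$ are bounded in $C^1([-T,T];H^s)$ for every $s$, by
\eqref{smooth} and the equation. The Arzel\`a-Ascoli theorem and a diagonal argument give a
subsequence converging as stated to a smooth solution of \eqref{BO}. By part (b) and
$\|u-v\|=\epsilon\|v\|$, we have $\dist(u_j(t),\M_N)\to0$. The limit therefore lies in the
closed set $\M_N$, and Lemma \ref{GKlem}(c) applies.

Conversely, let $w$ solve \eqref{BO} in $\M_N$ with $\|w\|\le r_1/2$. By part (c),
$(1-\epsilon_j\Hi)w(0)\in\A_{\epsilon_j}$, so it equals $S_{\epsilon_j}(t_j)\phi_j$ for some
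$\phi_j$ with $\|\phi_j\|\le r_2$. Every limit of the corresponding $u_j$ equals $w(0)$ at
time zero. It equals $w$ by uniqueness of smooth solutions of \eqref{BO}. $\hfill\Box$

\medskip
{\bf Proof of Theorem \ref{thm2}.} Here norms are taken in $L^2(\R,dx)$, and $\epsilon$ is
fixed. Let $I_\ell=[-\pi\ell,\pi\ell]$. Restrict $\phi$ to $I_\ell$, subtract its mean, which
is $O(\ell^{-1/2})$, and extend periodically. Let $u_\ell$ be the $2\pi\ell$-periodic solution
with this datum, and define $v_\ell$ and $\Psi_\ell$ as in the statement.

The function $\ell u_\ell(\ell x,\ell^2t)$ solves \eqref{BOB} on $\T$. By \eqref{energy}, the
square of its normalized $L^2$ norm is at most $\ell\|\phi\|^2/2\pi$ at all times. Apply
Proposition \ref{gauss} with $n=\lceil\ell\xi\rceil$ and scale back. A constant phase in
$\Psi_\ell$ is irrelevant, so for $\xi\ge C_0\|\phi\|^2$ we obtain
\begin{equation}\label{per}
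\|P_{>\xi+1/\ell}\,\partial_x\Psi_\ell(t)\|_{L^2(I_\ell)}\le e^{-\epsilon\xi^2t/2}\|\phi\| .
\end{equation}

We now let $\ell\to\infty$. By \eqref{energy}, $1_{I_\ell}u_\ell$ is bounded in
$L^\infty_tL^2_x$ and $1_{I_\ell}\partial_xu_\ell$ is bounded in $L^2_{t,x}$. On a fixed
compactly supported test function, the periodic Hilbert transform differs from that of the
line by $O(\ell^{-1/2})$ in $L^2(I_\ell)$. Hence the equation and the Aubin-Lions lemma give a
subsequence of $1_{I_\ell}u_\ell$ converging in $L^2_{loc}$, and weakly in $L^2$ at each time,
to a solution on the line with datum $\phi$. By uniqueness the limit is $u$.

It follows that $1_{I_\ell}v_\ell(t)\rightharpoonup v(t)$, so $\Psi_\ell(t)\to\Psi(t)$
boundedly and pointwise. Test \eqref{per} against the periodization of a Schwartz function
whose Fourier transform has compact support in $(\xi,\infty)$. Passing to the limit gives
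\eqref{line1}.

Let $G=\partial_x\Psi(t)$, so $\|G\|\le\|\phi\|$. For $y>0$, \eqref{line1} gives
\[
\|e^{yD}G\|^2=\int_\R2ye^{2y\xi}\|P_{>\xi}G\|^2\,d\xi
\le\|\phi\|^2\Big(e^{2C_0y\|\phi\|^2}+2y\sqrt{\frac{\pi}{\epsilon t}}\,
e^{y^2/(\epsilon t)}\Big).
\]
This is finite for all $y$, and at most $C\|\phi\|^2$ for
$y\le y_0:=\min\{\sqrt{\epsilon t},\|\phi\|^{-2}\}$. Thus $\Psi$ extends holomorphically to
the lower half-plane by
\[
\Psi(x-iy)=\Psi(x)+\Big(\frac{e^{yD}-1}{iD}\,G\Big)(x).
\]
For $2y\le y_0$, the Cauchy-Schwarz inequality bounds the last term by
\[
C\Big(\int_\R\frac{(e^{y\xi}-1)^2}{\xi^2(1+e^{4y\xi})}\,d\xi\Big)^{1/2}
\big(\|G\|+\|e^{2yD}G\|\big)\le C\sqrt y\,\|\phi\| .
\]
Since $|\Psi|=1$ on $\R$, we get $|\Psi(x-iy)|\ge1/2$ for $0\le y\le cy_0$.

Consequently $v=i\partial_x\Psi/\Psi$ is meromorphic in the lower half-plane, with simple
poles, and $\|v(\cdot-iy)\|\le C\|\phi\|$ for $0\le y\le cy_0$. As $v$ is real, the
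Paley-Wiener theorem gives \eqref{line2}, and reflection extends $v$ meromorphically to
$\mathbb C$. The function $v_+=v-v_-$ is then holomorphic for $\im x>-cy_0$ and meromorphic
in the lower half-plane, and the symmetric statement holds for $v_-$. So
$u=(1+i\epsilon)v_++(1-i\epsilon)v_-$ is meromorphic in $\mathbb C$ with simple poles.
$\hfill\Box$

\end{document}
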